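\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\bE}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{Latin transversals with uniform marginals \\ in the asymptotically optimal range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lov\'asz Local Lemma gives a latin transversal of an $n\times n$ array whenever each color appears at most $27n/256$ times. In this range, Harris, Iliopoulos \& Kolmogorov showed that a resampling algorithm selects every cell with probability between $0.53/n$ and $1.59/n$.

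We show that if each color appears at most $n-n^{1-\kappa}$ times, where $\kappa>0$ is an absolute constant and $n$ is large, then the array can be \emph{partitioned} into latin transversals in expected polynomial time. A random member of the partition contains each cell with probability exactly $1/n$. The statement is false for $\kappa>1/2$. This answers a question of Pokrovskiy \& Sudakov, and for large $n$ it removes the power-of-two hypothesis from a theorem of Alon, Spencer \& Tetali.
\end{abstract}

\section{Introduction}

Consider an $n\times n$ array $C$ of colors, in which no color is used more than $\Delta$ times. Colors may repeat within a row or a column. A \emph{latin transversal} is a permutation $\pi$ for which the $n$ colors $C(i,\pi i)$ are all different. Finding one is a standard benchmark for the Lov\'asz Local Lemma (LLL). Erd\H os \& Spencer \cite{ES} introduced the lopsided LLL to handle $\Delta\le (n-1)/16$. The cluster-expansion criterion \cite{BFPS} raised this to $\Delta\le 27n/256$, and Harris \& Srinivasan \cite{HS} gave a matching algorithm. To our knowledge, no better constant has been obtained. Pokrovskiy \& Sudakov \cite{PS} asked for the best constant and suggested that it is $1-o(1)$.

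One can also ask how evenly the transversals cover the array. Improving on \cite{Harris}, Harris, Iliopoulos \& Kolmogorov \cite[Theorem 1.1]{HIK} used commutativity of resampling oracles to show that, for $\Delta\le 27n/256$, their Search Algorithm satisfies
\begin{equation}\label{eq:hik}
0.53/n\le \Pr(\pi i=j)\le 1.59/n\qquad\text{for every cell }(i,j).
\end{equation}
They viewed this as a fractional version of a theorem of Alon, Spencer \& Tetali \cite{AST}, which partitions the array into latin transversals when $n$ is a power of two and $\Delta/n$ is a sufficiently small constant. The case of general $n$ was left open in \cite{AST}. Harvey \& Vondr\'ak \cite{HV} found linearly many disjoint latin transversals, again for small $\Delta/n$.

Two partial results are known for $\Delta$ close to $n$. If no color repeats in a row or column, Montgomery, Pokrovskiy \& Sudakov \cite{MPS} find $(1-o(1))n$ disjoint latin transversals for $\Delta\le(1-o(1))n$. If every color appears exactly $n$ times, with repetitions allowed, Chakraborti, Christoph, Hunter, Montgomery \& Petrov \cite{CCHMP} find $n-n^{1-\Omega(1)}$ disjoint \emph{partial} transversals of size $n-n^{1-\Omega(1)}$.

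Our goal is to settle the existence, distribution and partition questions together, up to the lower-order term in $\Delta$. We show the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $\kappa>0$ with the following property for all sufficiently large $n$. If each color appears at most $\Delta\le n-n^{1-\kappa}$ times, then the array can be partitioned into $n$ latin transversals, by a randomized algorithm with expected polynomial running time. In particular, we can generate a latin transversal $\pi$ with
$$
\Pr(\pi i=j)=1/n\qquad\text{for every cell }(i,j).
$$
\end{theorem}

We complement this in two ways.
\begin{itemize}
\item There are arrays with $\Delta=n-(\frac12+o(1))\sqrt n$ for which no distribution on latin transversals has uniform marginals (Proposition~\ref{prop:lower}). So the threshold for both conclusions lies between $n-n^{1-\kappa}$ and $n-\Omega(\sqrt n)$.
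\item For rainbow perfect matchings of $K_n$, the range $\Delta\le 27n/256$ of \cite{HIK} extends to $\Delta\le n-n^{1-\Omega(1)}$, with asymptotically uniform marginals (Theorem~\ref{thm:clique}).
\end{itemize}

We do not determine the optimal exponent, and our $\kappa$ is very small. Also, our algorithm is different from the Search Algorithm and much slower; we make no claim about the constants in (\ref{eq:hik}) for that particular algorithm.

\subsection{Overview of our approach}

A partition into latin transversals is a triangle decomposition of $K_{n,n,n}$ with one extra constraint for each pair of a color and a transversal. We set aside an absorber, decompose the rest fractionally, round by a nibble, and absorb what is left. The difficulty at every stage comes from rows and columns that contain few colors. Such a row may become impossible to cover once two colors are reserved, and it violates the codegree hypothesis of the nibble.

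We use three tools to deal with this. First, we arrange these rows and columns as the edges of a \emph{forest on the colors} with small components. The forest tells us which colors can be reserved together, and we build the absorber around it. Second, we restore a fractional decomposition by letting the effect of each reserved color diffuse through the array. Third, we assign colors to rows and columns by a random matching before running the nibble. This last idea is due to \cite{CCHMP}. An exact result needs a matching that misses \emph{none} of the relevant rows and columns, and we obtain one from the monomer-dimer model at very large activities.

The layout of the absorber, a multigraph whose edges are replaced by paths and whose short cycles receive private gadgets, follows the refined absorption method of Delcourt \& Postle \cite{DP}. A tripartite version of their theorem is quoted in \cite{LP}, and a formulation with directed trails appears in \cite{CFS}. Since we must control colors, we give a direct construction.

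\subsection{Outline of the paper}

In Section~\ref{sec:forest}, we construct the forest and use it to connect rows to columns.

In Section~\ref{sec:absorber}, we build the absorber.

In Section~\ref{sec:frac}, we decompose its complement fractionally.

In Section~\ref{sec:round}, we prepare this decomposition for rounding.

In Section~\ref{sec:finish}, we prove Theorem~\ref{thm:main} and the two complementary results. Two general lemmas on random matchings are proved in the appendices.

\subsection{Definitions}

Rows and columns are called \emph{lines}. We introduce $n$ \emph{labels}, one for each transversal. Let $K$ be the complete tripartite graph on rows, columns and labels, oriented from rows to columns, columns to labels, and labels to rows. Its edges are the \emph{cells} $(i,j)$ and the \emph{slots} $(v,\ell)$, where $v$ is a line and $\ell$ is a label. The \emph{token} of a triangle $(i,j,\ell)$ is the pair $(C(i,j),\ell)$. A \emph{latin decomposition} of an edge set is a partition into triangles with distinct tokens. We need a latin decomposition of $K$.

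A \emph{circulation} is a flow on $K$, possibly with negative values, that is conserved at every vertex. An edge set is \emph{balanced} if its indicator is a circulation. Given weights on triangles, the \emph{load} of an edge or token is the total weight of the triangles using it.

We use the parameters
$$
\eps=1/\lceil n^{\kappa}\rceil,\qquad s=4/\eps,\qquad \delta=\eps^{k_1},\qquad h=\delta^{k_2},\qquad \zeta=h^{k_3}.
$$
Here $k_1,k_2,k_3$ are large absolute integers, and $\kappa$ is small enough that $\zeta\ge n^{-1/1000}$. Constants in $O(\cdot)$ do not depend on $k_1,k_2,k_3$. Note that $1/\eps$ exceeds every fixed power of $\log n$. Each color has at most $(1-\eps)n$ cells. Merging colors only makes the problem harder, so by repeatedly merging two colors of size at most $(1-\eps)n/2$, \textbf{we assume that there are at most $3n$ colors.}

We write \emph{whp} for probability $1-n^{-\omega(1)}$, and take polynomial union bounds without comment. We use three standard inequalities (see \cite{McD}).
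\begin{itemize}
\item[(C1)] If $Y_1,Y_2,\ldots\in[0,b]$ are revealed in turn, then whp $\sum Y_k\le 2\sum\bE[Y_k\mid\text{past}]+b\log^2n$. (Indeed, $\exp(\sum(Y_k-2\bE[Y_k\mid\text{past}])/b)$ is a supermartingale.)
\item[(C2)] If $f$ is a function of independent variables, and the $k$th variable affects $f$ by at most $a_k$, then whp $|f-\bE f|\le(\sum a_k^2)^{1/2}\log n$.
\item[(C3)] If these variables are Bernoulli with means $p_k$, then whp $|f-\bE f|\le\bigl((\sum p_ka_k^2)^{1/2}+\max a_k\bigr)\log^2n$.
\end{itemize}

\section{A forest on the colors}\label{sec:forest}

The cells of color $c$ in a line $v$ form a \emph{class}; let $w_{vc}n$ be its size. The class is \emph{heavy} if $w_{vc}\ge\delta$ and \emph{light} otherwise. Set $w^-_{vc}=w_{vc}$ for light classes and $w^-_{vc}=0$ for heavy ones. We call $v$ \emph{diffuse} if $\sum_cw^-_{vc}\ge\eps/4$, and \emph{concentrated} otherwise.

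For concentrated $v$, let $(z_{vc})_c$ be the probability distribution on its heavy colors proportional to $w_{vc}$. A color is heavy in at most $1/\delta$ rows and $1/\delta$ columns, so at most $\delta^{-2}$ of its cells lie in two heavy classes. Hence every color $c$ satisfies
\begin{equation}\label{eq:z}
\sum_v z_{vc}\le\frac{(1-\eps)n+\delta^{-2}}{(1-\eps/4)n}\le1-\eps/2.
\end{equation}

The next result is a quantitative form of a theorem of Lov\'asz \cite{Lov} on bipartite graphs with positive surplus.

\begin{proposition}
There is a forest $\cT$ whose vertices are the colors and whose edges are the concentrated lines, such that each line joins two of its heavy colors and each component has at most $s$ vertices.
\end{proposition}
\begin{proof}
View $z$ as a weighted bipartite graph between concentrated lines and colors. By shifting weight alternately around cycles, make its support acyclic without changing any vertex sum. By (\ref{eq:z}), each line still has at least two neighbors. Root each component at a color. Call a line \emph{thin} if it has exactly one child. In $\cT$, let a thin line join its parent and its child, and let every other line join two of its children. The result is a forest.

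Consider the subtrees formed by the thin lines alone. If one has $k$ lines, then their whole weight lies on its $k+1$ colors. So $k\le(1-\eps/2)(k+1)$, which gives $k+1\le2/\eps$. Every other line joins the top colors of two such subtrees. A color has only one parent, so each subtree is joined to at most one other.
\end{proof}

From now on, a \emph{tree} is a component of $\cT$. A cell \emph{lies in} the tree of its color, so each tree contains at most $sn$ cells. We put $w^-_{v\tau}=\sum_{c\in\tau}w^-_{vc}$. Root each tree arbitrarily. For a concentrated line $v$, let $\tau(v)$ be the tree containing the edge $v$, and let $m(v)$ be the end of this edge farther from the root.

\begin{definition}[Compatibility]
Two cells of a line $v$ are \emph{compatible} if their colors are equal or lie in different components of $\cT-v$. Here $\cT-v=\cT$ if $v$ is diffuse.
\end{definition}

A concentrated line has two \emph{zones}: the classes of the two colors it joins in $\cT$. A diffuse line has one zone: the union of its light classes. Every zone has at least $\delta n$ cells.

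\begin{observation}\label{obs:turn}
Fix a line.
\begin{enumerate}
\item For any cells $e,e'$ of the line, at least $\delta n$ cells are compatible with $e$. For at least $\delta^2n^2$ pairs $(f,f')$, consecutive members of $e,f,f',e'$ are compatible.
\item In any set $I$ of its cells, at least $3|I|/4$ are compatible with at least $|I|/(4s)$ members of $I$.
\end{enumerate}
\end{observation}
\begin{proof}
In a concentrated line, every cell is compatible with all of some zone, and any two cells from the zones are compatible. In a diffuse line, at least $\eps n/4-2s\delta n\ge\delta n$ cells of the zone avoid any two given trees. This proves the first part.

For the second, a cell whose component contains at most half of $I$ is compatible with at least half of $I$. At most one component contains more. Its colors that occur fewer than $|I|/(4s)$ times in $I$ account for at most $|I|/4$ cells.
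\end{proof}

We now consider walks in the bipartite graph of rows and columns, whose edges are cells.

\begin{lemma}\label{lem:walk}
Let $i$ be a row and $j$ a column, with zones $\Gamma_i,\Gamma_j$. There is a distribution on walks from $i$ to $j$, with between $5$ and $11$ cells, such that:
\begin{enumerate}
\item consecutive cells are compatible;
\item the first and last cells lie in $\Gamma_i$ and $\Gamma_j$, and each such pair has probability at most $2/(|\Gamma_i||\Gamma_j|)$;
\item each walk with $k$ interior lines has probability at most $\delta^{-O(1)}n^{-k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We grow a short walk from each end and join the two by a bridge.

From $i$, move along a uniform cell of $\Gamma_i$ to a line $v_1$, and then along a uniform compatible cell to a line $v_2$. If the color of this second cell occurs fewer than $\delta^3n$ times in $v_2$, stop. Otherwise, move along a uniform cell of that color to a line $v_3$, and stop there. Let $v$ be the final line. We claim that, for any fixed map $\tau^*$ from lines to trees,
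\begin{equation}\label{eq:junction}
\Pr(\text{the last cell lies in }\tau^*(v))=O(s\delta).
\end{equation}
Each pair $(v_1,v_2)$ has probability at most $(\delta n)^{-2}$. If we stop at $v_2$, there are at most $s\delta^3n$ bad values of $v_1$ for each $v_2$, contributing $s\delta$. If we continue, each triple has probability at most $\delta^{-5}n^{-3}$. Given $v_3$, at most $s\delta^{-3}$ choices of $v_2$ contain some color of $\tau^*(v_3)$ at least $\delta^3n$ times. This contributes $s\delta^{-8}/n$, proving (\ref{eq:junction}). Independently, grow such a walk from $j$, ending at $v'$.

If one of $v,v'$ is a row and the other a column, the bridge is the cell between them. Otherwise, say both are columns. For columns $a,b$, let $I_{ab}$ be the set of rows $r$ such that consecutive members of $(r,v),(r,a),(r,b),(r,v')$ are compatible. By Observation~\ref{obs:turn}(1), at least $\delta^2n^2/2$ pairs have $|I_{ab}|\ge\delta^2n/2$. For such a pair, Observation~\ref{obs:turn}(2), applied in columns $a$ and $b$, gives at least $|I_{ab}|^3/(32s^2)$ triples $r_1,r_2,r_3\in I_{ab}$ for which consecutive cells of the walk
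$$
v,\ r_1,\ a,\ r_2,\ b,\ r_3,\ v'
$$
are compatible. Let the bridge be uniform among these $\delta^{O(1)}n^5$ or more walks.

We may sample a bridge for every pair $(v,v')$ in advance. Conditional on these bridges and on the walk from the other end, (\ref{eq:junction}) shows that the two cells at each junction lie in different trees with probability $1-O(s\delta)$. Conditioning on this at both junctions gives the required distribution.
\end{proof}

\section{The absorber}\label{sec:absorber}

We use the following standard random greedy procedure three times. There are polynomially many \emph{demands}. Each has a distribution on \emph{candidates}, which are sets of $O(1)$ elements of some ground set. The \emph{congestion} $\sigma(a)$ of an element $a$ is the sum, over all demands, of the probability that the candidate contains $a$.

\begin{lemma}\label{lem:greedy}
Suppose all congestions are at most $\log^{-3}n$, and each demand's candidate meets a given forbidden set with probability at most $1/4$. Then whp we can choose pairwise disjoint candidates, one for each demand, avoiding the forbidden set. For any fixed function $\omega\ge0$, whp the chosen elements have total weight $O(\sum_a\omega(a)\sigma(a)+\max\omega\cdot\log^2n)$.
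\end{lemma}
\begin{proof}
Draw the candidates in turn, each conditioned to avoid the forbidden set and the earlier choices. Halt if this condition has probability below $1/2$. Until we halt, probabilities are at most doubled, so (C1) gives the weight bound. Apply it with $\omega(a)$ equal to the probability that a given demand's candidate contains $a$. The earlier choices then block this demand with probability $O(1/\log n)$, so whp we never halt.
\end{proof}

In this section the ground set consists of the edges of $K$ and the pairs $(\tau,\ell)$ of a tree and a label. We call these elements \emph{resources}. Taking $(\tau,\ell)$ is called \emph{claiming} $\tau$ for $\ell$. An edge \emph{meets} its two ends, a cell also meets its tree, and $(\tau,\ell)$ meets $\tau$ and $\ell$. Each line, label or tree meets $O(sn)$ resources.

A \emph{test} is a nonnegative function on lines or on trees, with values at most $\delta\eps^{-O(1)}$ and sum at most $\eps^{-O(1)}$. We fix polynomially many tests in advance: the functions $v\mapsto w^-_{v\tau}$, the functions $\tau\mapsto w^-_{v\tau}$, and those in (\ref{eq:tests}) below. They depend only on the array and the rooted forest.

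\begin{definition}[Sparse set]
A set $R$ of resources is \emph{sparse} if
\begin{itemize}
\item[(S1)] each line, label or tree meets at most $h\delta^{-O(1)}n$ members of $R$;
\item[(S2)] $\sum_{a:(a,\ell)\in R}\omega(a)\le\delta\eps^{-O(1)}$ for every label $\ell$ and each of the fixed tests $\omega$.
\end{itemize}
\end{definition}

\subsection{The reserve}

Let $p=h^2$. We choose an edge set $X$ by the following independent choices. Each cell enters $X$ with probability $p$, unless its two lines are edges of the same tree. Each slot of a diffuse line enters $X$ with probability $p$. Each pair $(\tau,\ell)$ is claimed with probability $p$. In that case we pick a uniform color $c\in\tau$ and call the token $(c,\ell)$ \emph{spare}. For every edge $v$ of $\tau$, we then put $(v,\ell)$ into $X$, and give this slot a \emph{private color}: the end of $v$ farther from $c$.

A triangle through an edge $a$ is \emph{supported} if its other two edges are in $X$. A cell of a line is \emph{rare} in that line if its class has fewer than $\sqrt\zeta\,n$ cells. Let $\rho=p^3/(2s)$.

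\begin{proposition}\label{prop:reserve}
Whp $X$ has maximum degree $O(pn)$, the resources taken so far form a sparse set, and the following hold.
\begin{enumerate}
\item For each cell, at least a $\rho$ fraction of the triangles through it are supported and have spare tokens.
\item For each slot $(v,\ell)$ and each class of $v$ of size at least $\zeta^2n$, at least a $\rho$ fraction of the class gives supported triangles through the slot.
\item For each slot $(v,\ell)$ where $v$ has at least $\delta^2n$ rare cells, at least a $\rho$ fraction of these give supported triangles through the slot with spare tokens.
\end{enumerate}
\end{proposition}
\begin{proof}
The degree bound and sparsity follow from (C1). In each of the three parts, all but at most $s$ of the triangles qualify with probability at least $2\rho$. Now apply (C2). In the first part, the labels are independent. In the second, each choice affects at most $s$ triangles. In the third, each choice affects $O(s\sqrt\zeta\,n)$ triangles and the effects sum to $O(n)$. The deviation there is $O(s^{1/2}\zeta^{1/4}n\log n)=o(\rho\delta^2n)$.
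\end{proof}

\subsection{Reducing to short cycles}

An unknown balanced subset of $X$ will be used in the last step of the proof. We next prepare for all possibilities. A cycle of $K$, traversed in either direction and not necessarily following the orientation, defines a circulation.

\begin{lemma}\label{lem:basis}
There is a family $\mathcal Z$ of cycles of length at most four in $K$, with each edge in $\log^{O(1)}n$ of them and each vertex in $O(hn)$, such that every circulation on $X$ with values in $\{0,\pm1\}$ is an integer combination of $\mathcal Z$ with coefficients of size $\log^{O(1)}n$.
\end{lemma}
\begin{proof}
On any finite set there is an explicit graph with bounded degree and edge expansion $\Omega(1)$; see \cite{Alon}. By the max-flow min-cut theorem, every integer function on its vertices with sum zero and values of size at most $b$ is the divergence of an integer flow with values $O(b)$.

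In each part of $K$, fix $r=\lceil hn\rceil$ \emph{hub} vertices. Let $\psi$ send each vertex independently to a uniform hub of its own part. Apply $\psi$ to $X$ one part at a time, obtaining multigraphs $X=X_0,X_1,X_2,X_3$. Whp each hub has $O(1/h)$ preimages, so all degrees are $O(hn)$. By (C1), whp the edge multiplicities are $O(\log^2n)$ after one end has been mapped, and $O(\log^4n)$ after both have.

Let $D$ be the image of our circulation on $X_k$, and let $u$ be in the next part to be mapped. The function $v\mapsto D(u,v)$, the net flow out of $u$, has sum zero. Write it as the divergence of a flow on a fixed expander on the neighbors of $u$ in $X_k$. For each expander edge $vv'$, subtract the corresponding multiple of the cycle $u,v,\psi(u),v'$, doing nothing if $\psi(u)=u$. This moves the flow at $u$ to $\psi(u)$. Doing so for all $u$ gives the image on $X_{k+1}$. An edge or vertex lies in $O(1)$ of these cycles for each unit of its multiplicity or degree in $X_k$ and $X_{k+1}$.

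After three steps, we have a circulation on the hubs with values $O(\log^4n)$. Identify each hub set with $\mathbb Z_r$. The triangles with row $a$, label $b$ and column $a+b$ are edge-disjoint. Use them to cancel all flow between rows and labels. What remains is a matrix $D(a,b)$ with zero row and column sums, where $a$ ranges over the $r$ hub columns and $b$ over the other $2r$ hubs. Fix an expander on each of these two sets.

Write each $D(\cdot,b)$ as the divergence of an integer flow $F_b$ with values of size at most an integer $L=O(\log^4n)$. Then $F=\sum_bF_b$ is a circulation with values of size at most $2rL$. An integer circulation $F$ bounded by $kL$ is a sum of $k$ integer circulations bounded by $L$: round $F/k$ to an integer circulation, edge by edge up or down, subtract it, and use induction. Subtracting these summands from the $F_b$, we may assume that $\sum_bF_b=0$.

For each expander edge $aa'$, the function $b\mapsto F_b(aa')$ now has sum zero, so it is the divergence of an integer flow with values $O(L)$ on the second expander. This writes $D$ as a combination of the cycles $a,b,a',b'$, where $aa'$ and $bb'$ are expander edges, with coefficients $O(L)$. Each edge lies in $O(1)$ of these cycles.
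\end{proof}

Let $\mu=\log^{O(1)}n$ be the product of the two polylogarithmic bounds in Lemma~\ref{lem:basis}. For $u,v$ in different parts, a \emph{link} from $u$ to $v$ is a directed path of length four or five in $K$. We demand $\mu$ links in each direction for every edge of a cycle in $\mathcal Z$. For every edge $e\in X$, we also demand one link $\bar e$ from its head to its tail.

A candidate link has uniform interior vertices, conditioned on being a path in which no interior line is an edge of the same tree as another of its lines. Its resources are its edges, together with $(\tau(v),\ell)$ for each of its slots $(v,\ell)$ with $v$ concentrated. Such a slot gets the private color $m(v)$.

Each vertex is an end of at most $hn\log^{O(1)}n$ links, and each edge of a link has a random end. So all congestions are at most $sh\log^{O(1)}n$. By (S1), a candidate meets the resources of the reserve with probability at most $h\delta^{-O(1)}$. Lemma~\ref{lem:greedy} therefore gives links whose resources are disjoint, avoid those of the reserve, and form a sparse set. Let $A$ be the set of their edges.

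\begin{proposition}\label{prop:cycles}
There is a family $\mathcal C$ of directed cycles in $X\cup A$, each of length at most $20$, such that:
\begin{enumerate}
\item each edge lies in $\log^{O(1)}n$ of them;
\item for each balanced $U\subseteq X$, the set $(X\setminus U)\cup A$ is an edge-disjoint union of members of $\mathcal C$;
\item two lines that are consecutive on a member of $\mathcal C$, ignoring labels, are not edges of the same tree.
\end{enumerate}
\end{proposition}
\begin{proof}
Take all closed trails of three kinds: an edge $e\in X$ followed by $\bar e$; two opposite links; and a cycle of $\mathcal Z$, in either direction, with each edge replaced by any corresponding link. Split each trail into directed cycles. This defines $\mathcal C$, and the first part is clear.

For the second, remove $e$ and $\bar e$ for each $e\in X\setminus U$. Counting each remaining link as one unit of flow between its ends, we get the circulation $-\one_U$. Express it by Lemma~\ref{lem:basis} and remove the corresponding trails; there are enough links by the choice of $\mu$. The net flow is now zero, so the remaining links form opposite pairs.

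The third part holds by construction for lines joined by a cell, and for lines joined through a label by two slots of one link. In the remaining case, the two slots belong to different links, or to a link and $X$, because a trail has at most one edge of $X$. If both lines are concentrated, their trees were claimed separately for the same label, so they differ.
\end{proof}

\subsection{Switchers}

For each $Z\in\mathcal C$ we now build an edge set $S_Z$, called a \emph{switcher}, such that $S_Z$ and $S_Z\cup Z$ both have latin decompositions.

Cut $Z$ at its lines into \emph{segments}. These are alternately a cell $i\to j$ and a path $j\to\ell\to i$. For each segment, draw two walks $P,P'$ from $i$ to $j$ by Lemma~\ref{lem:walk}, all independently. At a concentrated end $v$, we choose the zones as follows. For $P'$, use the class of $m(v)$. For $P$, use the class of the private color of $(v,\ell)$ if the segment passes through $\ell$, and use a zone compatible with $e$ if the segment is a cell $e$. We form four types of \emph{pieces}:
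\begin{itemize}
\item[(I)] the path $P$, for each segment through a label $\ell$;
\item[(II)] the cycle $P+e$, for each segment that is a cell $e$;
\item[(III)] the cycle $P+P'$, for each segment;
\item[(IV)] the single cycle formed by all the walks $P'$.
\end{itemize}
A piece of type (I) has label $\ell$. The other pieces get independent uniform labels.

Call a cell \emph{anchored} if it belongs to $Z$ or is the end cell of a walk at a concentrated line of $Z$. The colors of anchored cells are not random. The other cells of the walks are \emph{free}.

\begin{proposition}\label{prop:generic}
With probability $1-o(1)$, the following hold.
\begin{enumerate}
\item The random labels and the interior lines of the walks are all distinct and are not on $Z$.
\item A free cell shares its tree with no anchored cell, and with no free cell other than a neighbor on its walk.
\item In each piece, two cells of the same color are consecutive. Distinct colors of the piece lie in distinct components of the forest obtained from $\cT$ by deleting the lines of the piece.
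\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:walk}(3), the first part fails with probability at most $\delta^{-O(1)}/n$. Since a tree has at most $sn$ cells, the same bound applies to a cell with two interior ends sharing a tree with an anchored or non-neighboring cell. By Lemma~\ref{lem:walk}(2), an end cell at a diffuse line shares a tree with an anchored cell or another end cell with probability $O(s\delta/\eps)$. This proves the second part.

We deduce the third part from these. A tree containing a free cell contains just that cell, or two consecutive compatible cells. In types (I)--(III), the same is true for anchored cells, by the choice of zones and Proposition~\ref{prop:cycles}(3). In type (IV), each concentrated line $v$ of $Z$ contributes two consecutive cells of color $m(v)$. After these lines are deleted, the colors $m(v)$ are the top vertices of distinct components.
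\end{proof}

We condition on these events. Each cell of a piece forms a triangle with the label of the piece, and we mark these triangles alternately \emph{on} and \emph{off} along the piece. In type (I), the two end cells are on. In type (II), the cell $e$ is on. In type (III), each cell of $P$ gets the opposite mark to the one it has in type (I) or (II). In type (IV), each cell of $P'$ gets the opposite mark to the one it has in type (III). The last rule does alternate: the end cells of $P'$ are off for segments through labels and on for the others, and the two kinds of segment alternate.

Let $S_Z$ be the set of edges of the off triangles. Each cell of a walk is on once and off once. The same holds for each slot of a piece, except for the end slots in type (I), which belong to $Z$. Hence the off triangles decompose $S_Z$, and the on triangles decompose $S_Z\cup Z$.

The resources of the switcher are $S_Z$ and the pairs $(\tau,\ell)$ such that a piece with label $\ell$ has a cell in $\tau$. We omit the pairs arising from anchored cells in type (I). Those cells use private colors, whose trees are already claimed.

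\begin{proposition}
Whp we can choose switchers for all $Z\in\mathcal C$ whose resources are disjoint, avoid all earlier resources, and form a sparse set.
\end{proposition}
\begin{proof}
Each vertex lies on at most $h\delta^{-O(1)}n$ members of $\mathcal C$. By Lemma~\ref{lem:walk}(3), any one or two random vertices of a switcher take given values with probability at most $\delta^{-O(1)}/n$ or $\delta^{-O(1)}/n^2$, respectively. Every edge of $S_Z$ has a random end, so edges have congestion at most $h\delta^{-O(1)}$. A pair $(\tau,\ell)$ can arise in three ways.

First, $\ell$ may be a random label. Summed over all switchers, the expected number of cells in $\tau$ is at most $h\delta^{-O(1)}n$. This follows from the edge congestions for cells of walks, and from (S1) for cells of $X\cup A$. The contribution to the congestion is thus at most $h\delta^{-O(1)}$.

Second, $\ell$ may lie on $Z$ while the cell has two interior ends. That cell lies in $\tau$ with probability at most $s\delta^{-O(1)}/n$, which gives the same bound.

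Third, $\ell$ may lie on $Z$ while the cell is an end cell at a diffuse line $v$, with $(v,\ell)\in X\cup A$. That cell lies in $\tau$ with probability $O(w^-_{v\tau}/\eps)$. By (S2) for $v\mapsto w^-_{v\tau}$ and Proposition~\ref{prop:cycles}(1), the contribution is at most $\delta\eps^{-O(1)}$. Moreover, these contributions sum to at most $h\delta^{-O(1)}n$ for a fixed $\ell$. They also do so for a fixed $\tau$, because $\sum_vw^-_{v\tau}\le2s$.

A candidate hits an earlier resource in the third way with probability at most $\delta\eps^{-O(1)}$, by (S2) for $\tau\mapsto w^-_{v\tau}$. It hits one in any other way with probability at most $h\delta^{-O(1)}$, by (S1). So Lemma~\ref{lem:greedy} applies, and its weight bound gives (S1) and (S2).
\end{proof}

Let $B=X\cup A\cup\bigcup_ZS_Z$. Let $Y_\ell$ be the set of colors in trees claimed for $\ell$. The tokens of the on and off triangles are called \emph{absorber tokens}. Every spare or absorber token $(c,\ell)$ has $c\in Y_\ell$, and no token is of both kinds.

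\begin{proposition}\label{prop:absorber}
\begin{enumerate}
\item For each balanced $U\subseteq X$, the set $B\setminus U$ has a latin decomposition using only absorber tokens. In particular, $B$ is balanced.
\item For each label $\ell$, the concentrated lines $v$ with $(v,\ell)\notin B$ can be given distinct colors $m_\ell(v)$, each an end of the edge $v$, such that $(m_\ell(v),\ell)$ is neither spare nor an absorber token. If $\tau(v)$ is not claimed for $\ell$, then $m_\ell(v)=m(v)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Decompose $(X\setminus U)\cup A$ by Proposition~\ref{prop:cycles}. Take the on triangles for the cycles used, and the off triangles for all other cycles. A token in a tree claimed by a switcher occurs in one piece only, at most once with each mark. Every other absorber token comes from the private color of a single slot, and occurs only in triangles through that slot. So the tokens are distinct.

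For the second part, a tree claimed by the reserve has all its slots in $B$. In a tree that is unclaimed or claimed by a link, use $m(v)$. In a tree claimed by a switcher, delete the lines of the relevant piece. Each component contains at most one color of the piece. Root it at that color if there is one, and give each of its lines the end farther from the root.
\end{proof}

\section{A fractional decomposition of the complement}\label{sec:frac}

Let $G=K\setminus B$, which is balanced. The weight $1/n$ on every triangle is nearly a fractional decomposition of $G$, but it uses reserved tokens. Removing them can cost a concentrated line most of its weight. We move the lost weight to the color $m_\ell(v)$, reduce the use of that color by other lines, and continue. By (\ref{eq:z}), this process dies out geometrically.

\begin{proposition}\label{prop:frac}
There are weights $0\le x\le2/(\delta n)$ on the triangles of $G$ such that each edge of $G$ has load $1$, and spare and absorber tokens have load $0$. For every token, either its load is at most $1-\eps^3$, or all its triangles of positive weight share a slot.
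\end{proposition}
\begin{proof}
Define a matrix $N$, indexed by colors, whose row $m(v)$ is $(z_{vc})_c$ for each concentrated $v$ and whose other rows vanish. Its row sums are at most $1$, and its column sums are at most $1-\eps/2$. Put
$$
Q=\sum_{k\ge0}(1+\eps^2)^kN^k.
$$
The column sums of $Q$ are at most $3/\eps$. The row sums of $N^k$ are at most $\min\{1,3n(1-\eps/2)^k\}$. Splitting the series at $k=\eps^{-2}$ shows that the row sums of $Q$ are at most $3\eps^{-2}$. Consequently, for each line $v$ and color $c$, the functions
\begin{equation}\label{eq:tests}
\tau\mapsto\sum_{y\in\tau}\sum_{c'}w^-_{vc'}Q_{c'y},\qquad\qquad
\tau\mapsto\sum_{y\in\tau}\sum_{v',c'}w^-_{v'c}\,w_{v'c'}\,Q_{c'y}
\end{equation}
are tests.

For a label $\ell$, which we suppress from the notation, define
$$
g=Q\one_{Y_\ell},\qquad \bar g_c=\min\{1,g_c\},\qquad t_v=\sum_cw_{vc}g_c.
$$
A color is \emph{open} for $\ell$ if $g_c\le\eps/100$. A slot $(v,\ell)\in G$ is \emph{special} if $t_v\ge\eps^3$ or $v$ is an edge of a tree claimed for $\ell$. The other slots of $G$ are \emph{ordinary}.

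By (S1) and the bounds on $Q$, each of $\sum_vt_v$, $\sum_\ell t_v$ and $\sum_\ell g_c$ is at most $h\delta^{-O(1)}n$. So each line or label lies in at most $h\delta^{-O(1)}n$ special slots, and each color is open for all but $h\delta^{-O(1)}n$ labels. By (S2) for (\ref{eq:tests}), we also have
\begin{equation}\label{eq:light}
\sum_{c'}w^-_{vc'}g_{c'}\le\delta\eps^{-O(1)},\qquad\qquad\sum_{v'}w^-_{v'c}t_{v'}\le\delta\eps^{-O(1)}.
\end{equation}

\emph{Special slots.} For a special slot $(v,\ell)$, call a cell of $v$ \emph{usable} if it is in $G$ and its other line forms an ordinary slot with $\ell$. All but at most $\delta n/2$ cells of $v$ are usable. We distribute unit weight over the corresponding triangles.

If $v$ is concentrated, give weight $z_{vc}(1-\bar g_c)$ to each heavy color $c$, and an extra weight $\sum_cz_{vc}\bar g_c$ to $m_\ell(v)$. Spread the weight of each color uniformly over its usable cells. If $v$ is diffuse, spread the weight uniformly over the usable cells in light classes of open colors. By (\ref{eq:light}), there are at least $\eps n/8$ such cells. So the diffuse special slots give any token $(c,\ell)$ a load of at most $8\eps^{-4}\sum_vw^-_{vc}t_v\le\eps/100$.

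All these weights are at most $2/(\delta n)$. They give load at most $h\delta^{-O(1)}$ to each cell and each ordinary slot.

\emph{Ordinary slots.} Let $G'$ consist of the cells of $G$ and the ordinary slots. A triangle is \emph{allowed} if it lies in $G'$ and its color is open for its label. Each edge of $G'$ lies in only $O(\eps^2n)$ triangles of $K$ that are not allowed; for slots, this uses $t_v<\eps^3$. Give each allowed triangle weight $1/n$. Let $f$ be $\one_G$ minus the current edge loads. Then $f$ is a circulation supported on $G'$, with $\|f\|_\infty=O(\eps^2)$.

We correct this error in the spirit of regularity boosting \cite{GKLO}. Let $d_u$ be the flow of $f$ out of a vertex $u$. Let $d$ be the sum of $d_u$ over one part of $K$, which is the same for all three parts. Define
$$
\varphi(i,j,\ell)=\frac{f(i,j)+f(i,\ell)+f(j,\ell)}{n}-\frac{d_i+d_j+d_\ell}{n^2}+\frac{d}{n^3}.
$$
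Summing $\varphi$ over the triangles through any edge gives the value of $f$ there, and $\|\varphi\|_\infty\le7\|f\|_\infty/n$. Add $\varphi$ to the weights of the allowed triangles only. The new error is again a circulation on $G'$, now of norm $O(\eps^2)\|f\|_\infty$. On repeating this, the weights converge. In the limit, every edge of $G$ has load $1$ and every allowed triangle has weight $(1\pm O(\eps^2))/n$.

\emph{Token loads.} Fix $(c,\ell)$. If $g_c\ge1$, the token can only be used by the single slot with $m_\ell(v)=c$. This case includes all $c\in Y_\ell$, so spare and absorber tokens have load zero.

If $g_c<1$, then the tree of $c$ is unclaimed. Since $g=\one_{Y_\ell}+(1+\eps^2)Ng$, the extra weight on $c$ is at most $(Ng)_c=g_c/(1+\eps^2)$. If $c$ is not open, its load is therefore at most
$$
(1-g_c)(1-\eps/2)+g_c/(1+\eps^2)\le1-\eps^3.
$$
If $c$ is open, note that allowed triangles avoid the special slots and have weight at most $1/((1-\eps/4)n)$. Together with the weights $z_{vc}(1-\bar g_c)$, they contribute at most $1-\eps/2$, by the calculation in (\ref{eq:z}). The extra weight and the diffuse special slots each add at most $\eps/100$.
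\end{proof}

\section{Rounding}\label{sec:round}

We need two general lemmas, whose proofs are deferred to Appendices~\ref{app:md} and~\ref{app:nibble}. The point of the first is that it tolerates a slack of only $n^{-3/2}$, so that many prescribed vertices can all be covered at once.

\begin{lemma}\label{lem:md}
Let $H$ be a bipartite graph on $O(n)$ vertices with edge weights $q_e\ge1/n$. Suppose the vertex sums are at most $1-n^{-3/2}$ on one side and at most $1-n^{-1/100}$ on the other. There is a random matching $M$ with $\Pr(e\in M)=q_e$ and the following properties.
\begin{enumerate}
\item If $f$ is a function of the set of covered vertices, and changing the status of $u$ affects it by at most $a_u$, then whp $|f-\bE f|\le(\sum a_u^2)^{1/2}\log n$.
\item If $f=\sum_{e\in M}a_e$ with $0\le a_e\le n^{-0.99}$, then whp $|f-\bE f|\le n^{-0.1}$.
\item $M$ can be sampled in polynomial time, up to total variation error $n^{-10}$.
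\end{enumerate}
\end{lemma}

The second is a form of the nibble with test functions, as in \cite{Kahn,EGJ}. We include a proof to make the algorithm explicit.

\begin{lemma}\label{lem:nibble}
Let $1/n\le\xi\le\log^{-100}n$. Consider a nonnegatively weighted hypergraph of polynomial size, with edges of size three or four. Suppose each vertex has load at most $1$, and the edges through any two vertices have total weight at most $\xi$. A randomized polynomial-time algorithm finds a matching with the following property. For any fixed function $\omega$ with values in $[0,\xi]$ and sum at most $1$, supported on vertices of load at least $1-\xi$, whp the uncovered vertices have $\omega$-weight at most $\xi^{1/300}$.
\end{lemma}

The weights $x$ do not satisfy the hypothesis on pairs, since a token and a slot can share a large weight. We remove this problem by giving such tokens to individual slots.

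\begin{proposition}\label{prop:own}
There are weights $0\le x'\le n^{-0.9}$ with support contained in that of $x$, and an assignment of distinct slots of $G$ as \emph{owners} to some tokens, such that:
\begin{enumerate}
\item Each edge of $G$ has $x'$-load $1\pm\zeta^{1/3}$.
\item If $(c,\ell)$ is owned, its owner is a slot $(v,\ell)$ that lies in all its triangles of positive $x'$-weight. The token has positive $x$-load, and $w_{vc}\ge\zeta^2$.
\item An unowned token has $x'$-load at most $1$, of which at most $\zeta^{1/3}$ passes through any one edge.
\item If $(v,\ell)\in G$ is not an owner, then $v$ has at least $\delta^2n$ rare cells.
\item Let each owner spread unit mass uniformly over the triangles of $K$ that contain it and have its token. Then each edge of $K$ receives mass $O(1/\delta)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\gamma=\eps^3/2$. We treat the labels independently. Fix $\ell$, consider only the lines with $(v,\ell)\in G$, and view $x$ as a weighting of cells. A color of weight above $1-2\gamma$ is supported in one line. We temporarily split it into two colors, each of weight between $1/3$ and $2/3$.

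Whenever the cells of one color in a row have weight at least $\zeta$, call them a \emph{star} centered at that row. Then do the same for columns, among the cells not yet in stars. The remaining cells are \emph{loose}. Let $H$ be the bipartite graph between lines and colors with an edge $vc$ for each star, and let $b_{vc}$ be the weight of that star. Let $\beta_v=\sum_cb_{vc}$, and call $v$ \emph{full} if $\beta_v\ge1-\gamma$. Define
$$
r_v=\begin{cases}\beta_v/(1-n^{-3/2})&\text{if $v$ is full,}\\ 1-\gamma/2&\text{otherwise,}\end{cases}
\qquad\qquad q_{vc}=b_{vc}/r_v\ge\zeta/2.
$$
The sum of $q$ at a line is at most $1-n^{-3/2}$. If the loose cells of color $c$ have weight $L_c$, then the sum at $c$ is at most $(1-2\gamma-L_c)/(1-\gamma)\le1-\gamma-L_c$. Draw $M$ by Lemma~\ref{lem:md}. For each $vc\in M$, let $(v,\ell)$ own $(c,\ell)$.

Set $\alpha_v=1$ for full lines, and $\alpha_v=(1-r_v\one[v\text{ covered}])/(1-\beta_v)$ for the others. Then $\bE\alpha_v=1$ and $\gamma/2\le\alpha_v\le1/\gamma$. For a cell $e$ of color $c$ with lines $u,v$, define
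$$
\Phi_e=\begin{cases}\one[vc\in M]\,\alpha_u&\text{if $e$ is in a star centered at $v$,}\\ \one[c\text{ uncovered}]\,\alpha_u\alpha_v&\text{if $e$ is loose,}\end{cases}
\qquad\qquad x'(e)=x(e)\frac{\Phi_e}{\bE\Phi_e}.
$$
In the two cases, $\bE\Phi_e$ is at least $q_{vc}\gamma/2$ and $\gamma^3/4$, respectively. Thus $x'(e)\le\zeta^{-2}x(e)\le n^{-0.99}$, and $x'(e)\le4\gamma^{-5}x(e)$ for loose cells.

Consider the following sets $E$ of cells, each with a factor $\phi$ common to all its $\Phi_e$:
\begin{itemize}
\item[(a)] a star $vc$, with $\phi=\one[vc\in M]$;
\item[(b)] the cells of a line $v$ in stars centered elsewhere, with $\phi=\alpha_v$;
\item[(c)] the loose cells of a line $v$, with $\phi=\alpha_v$;
\item[(d)] the loose cells of a color $c$, with $\phi=\one[c\text{ uncovered}]$.
\end{itemize}
We claim that whp
\begin{equation}\label{eq:groups}
x'(E)=\phi\cdot\Bigl(\frac{x(E)}{\bE\phi}\pm\zeta^{2/5}\Bigr).
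\end{equation}
Write $x'(E)=\phi S$ by taking out the common factor. In cases (a), (c) and (d), $S$ depends only on the set of covered vertices. Each vertex affects it by at most $\zeta\eps^{-O(1)}$, and these effects sum to at most $\eps^{-O(1)}$. Here we use that the loose cells of one color in one line have weight below $\zeta$. In case (b), each star contributes at most one cell, so $S$ is a sum over $M$ with coefficients at most $n^{-0.99}$. In all cases, Lemma~\ref{lem:md} gives $S=\bE S\pm\sqrt\zeta\,\eps^{-O(1)}$ whp. Now $\phi$, $S$ and $1/\bE\phi$ are polynomially bounded, and $\bE[\phi S]=x(E)$. Hence $x(E)/\bE\phi=\bE S\pm\sqrt\zeta\,\eps^{-O(1)}$ as well, which proves (\ref{eq:groups}).

For the masses in part 5, a star lies in a class of size at least $\zeta\delta n/2\ge\zeta^2n$. A triangle through $(v,\ell)$ of color $c$ receives mass $1/(w_{vc}n)\le n^{-0.99}$ from that slot with probability at most $4w_{vc}/\delta$, and otherwise receives none from it. By Lemma~\ref{lem:md}(2), whp each slot of $\ell$ receives mass $O(1/\delta)$.

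Condition on this event, on (\ref{eq:groups}), and on every full line being covered. Together, these have probability $1-O(n^{-1/2})$. By (\ref{eq:groups}), the load of a slot $(v,\ell)$ is
$$
r_v\one[v\text{ covered}]+\alpha_v(1-\beta_v)\pm O(\zeta^{2/5}/\gamma)=1\pm o(\zeta^{1/3}).
$$
An uncovered color has load at most $L_c/(L_c+\gamma)+\zeta^{2/5}\le1-\gamma/2$, of which at most $4\gamma^{-5}\zeta$ lies in any one line. The two halves of a split color are stars with the same center. When we reunite them, the token is either owned by that center or has load zero. This proves parts 2 and 3, and parts 1 and 5 for slots.

The conditioning changes $\bE x'(e)$ by a factor $1\pm O(n^{-1/2}\zeta^{-2})$, and at most doubles the expected masses. Summing over the independent labels with (C2) gives parts 1 and 5 for cells, whp.

Finally, a line that owns no token is not full, so it has weight at least $\gamma$ outside its own stars. A color has at most $1/\zeta$ stars, so it contributes at most $\zeta+2/(\zeta\delta n)\le2\zeta$ to this weight. The line has at most $\zeta^{-1/2}$ classes that are not rare. Hence its rare cells carry weight at least $\gamma/2$, and there are at least $\gamma\delta n/4\ge\delta^2n$ of them.
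\end{proof}

\section{Completing the partition}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each edge $a\in G$, define a distribution $y_a$ on the triangles of $K$ through $a$. If $a$ is a cell, it is uniform. If $a$ is an owner, it is uniform on the triangles with the owned token. For any other slot $(v,\ell)$, it is uniform on the triangles given by the rare cells of $v$.

Let $b$ be an edge of $X$ or a spare token, and let $\omega_b(a)$ be the $y_a$-probability of using $b$. By Proposition~\ref{prop:own},
$$
\max_a\omega_b(a)\le\sqrt\zeta/\delta^2,\qquad\qquad\sum_a\omega_b(a)=O(\delta^{-2}).
$$
For the first bound, two edges lie in at most one triangle, and a line has fewer than $\sqrt\zeta\,n$ rare cells of any color. For the second, at most $n$ triangles use $b$, and each gets probability at most $1/(\delta^2n)$ from any edge that is not an owner. Owners contribute $O(1/\delta)$ to an edge and nothing to a spare token.

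Form a hypergraph whose vertices are the edges of $G$ and the unowned tokens. Each triangle of positive $x'$-weight gives a hyperedge, consisting of its three edges and, if it is unowned, its token. Apply Lemma~\ref{lem:nibble} with weights $x'/(1+\zeta^{1/3})$, with $\xi=2\zeta^{1/3}$, and with the functions $\omega_b$ scaled by $\Theta(\delta^2)$. We obtain edge-disjoint triangles. Their tokens are distinct, since all triangles with an owned token contain its owner. Whp the set $W$ of uncovered edges of $G$ satisfies $\omega_b(W)=O(\delta^{-2}\zeta^{1/900})$ for every $b$.

Now make each $a\in W$ a demand. Its candidate is drawn from $y_a$, conditioned on being supported and, unless $a$ is an owner, on having a spare token. By Proposition~\ref{prop:reserve}, this condition has probability at least $\rho$. The candidate uses two edges of $X$ and at most one spare token. All congestions are $O(\rho^{-1}\delta^{-2}\zeta^{1/900})\le\log^{-3}n$, so Lemma~\ref{lem:greedy} covers $W$ by triangles that use these elements disjointly. An owner in $W$ uses its own token. No other chosen triangle has that token, and it is neither spare nor an absorber token.

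We now have a latin decomposition of $G\cup U$, for some $U\subseteq X$, that avoids the absorber tokens. Both $G$ and $G\cup U$ are balanced, so $U$ is balanced. Proposition~\ref{prop:absorber} decomposes $B\setminus U$, completing a latin decomposition of $K$. The cells with a given label form a latin transversal, and a uniform label contains each cell with probability $1/n$.

It remains to discuss the running time. The candidate distributions have polynomially many outcomes and can be tabulated. Lemma~\ref{lem:basis} uses only flow computations. The matrix $Q$ is an inverse, and weights for the allowed triangles can be found by linear programming. In Proposition~\ref{prop:own}, we use Lemma~\ref{lem:md}(3) to estimate each $\bE\Phi_e$ within a factor $1\pm1/n$, which is well inside the error margins, and we condition by rejection sampling. So a run of polynomial length succeeds with probability $1-o(1)$. We check its output and repeat on failure.
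\end{proof}

\subsection{An application and a lower bound}

A perfect matching of an edge-colored graph is \emph{rainbow} if its colors are distinct. For $K_n$ with $\Delta\le27n/256$, the edge probabilities obtained in \cite{HIK} lie between $\frac{17}{32(n-1)}$ and $\frac{203}{128(n-1)}$.

\begin{theorem}\label{thm:clique}
Let $n$ be large and even, and color the edges of $K_n$ so that each color appears at most $n-n^{1-\kappa/2}$ times. In expected polynomial time, we can generate a rainbow perfect matching that contains each edge with probability $(1\pm n^{-\omega(1)})/(n-1)$.
\end{theorem}
\begin{proof}
Give the vertices independent uniform signs $\sigma_u$. A color with edge set $E$ has $\frac12(|E|-\sum_{uv\in E}\sigma_u\sigma_v)$ edges between the two sides. The sum is a quadratic polynomial with mean zero and variance $|E|\le n$. By hypercontractivity \cite[Theorem 9.23]{OD}, it exceeds $t\sqrt n$ in absolute value with probability $e^{-\Omega(t)}$ for large $t$. So whp every color has at most $n/2-(n/2)^{1-\kappa}$ crossing edges. This remains true given that the sides have equal size, an event of probability $\Omega(n^{-1/2})$.

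Sample an equal bipartition conditioned on this bound, and apply Theorem~\ref{thm:main} to the crossing edges. A given edge crosses with probability $(1\pm n^{-\omega(1)})\frac{n}{2(n-1)}$, and is then chosen with probability $2/n$.
\end{proof}

The range is asymptotically optimal, since $K_n$ can be colored with $n/2-1$ colors, each used $n+O(1)$ times. For arrays, the following example is a simple case of the obstruction used in \cite{PS,CCHMP}.

\begin{proposition}\label{prop:lower}
There are arrays with $\Delta=n-(\frac12+o(1))\sqrt n$ for which no distribution on latin transversals has all marginals equal to $1/n$.
\end{proposition}
\begin{proof}
Let $k=\lceil\sqrt n\rceil-1$, and consider the first $k$ rows and the first $k$ columns. There are $2k(n-k)$ cells in exactly one of these lines. Color them as evenly as possible with $2k-1$ colors, and give every other cell its own color. Then $\Delta=\lceil2k(n-k)/(2k-1)\rceil=n-(\frac12+o(1))\sqrt n$.

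A permutation that avoids the top left $k\times k$ block uses $2k$ of these cells, so it repeats a color. Thus every latin transversal meets the block, and some cell of the block has probability at least $1/k^2>1/n$.
\end{proof}

We leave open whether Theorem~\ref{thm:main} holds for $\Delta\le n-g$ with $g=O(\sqrt n)$. This would imply the conjecture of \cite{CCHMP} that an array with $n$ cells of each color has a partial transversal of size $n-O(\sqrt n)$. Indeed, recolor $g$ cells of each color with new colors; some member of the resulting partition contains at most $g$ recolored cells.

\appendix

\section{Proof of Lemma~\ref{lem:md}}\label{app:md}

The ingredients here are known. Monomer-dimer distributions with prescribed marginals were studied by Kahn \& Kayll \cite{KK}, and a recursive coupling of the kind below is used by Chen \& Gu \cite{CG}. The square-root bound on correlations goes back to \cite{BGKNT}; see also \cite{CLV}. The martingale argument follows \cite{PP,AP}.

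For activities $\lambda_e>0$, let $\nu_H$ give each matching probability proportional to $\prod_{e\in M}\lambda_e$, with normalizing constant $\Xi(\lambda)$. The vector $q$ is interior to the matching polytope of $H$. So the convex function $F(\theta)=\log\Xi(e^\theta)-\langle q,\theta\rangle$ has a minimizer, and there $\lambda=e^\theta$ gives marginals $q$. We use these activities.

\emph{A coupling.} For a vertex $u$, we can couple $\nu_H$ and $\nu_{H-u}$ so that the two matchings differ along a single, possibly trivial, path starting at $u$. Sample the partner of $u$ under $\nu_H$. If there is none, the rest has law $\nu_{H-u}$, and we make the matchings equal. If it is $u'$, the rest has law $\nu_{H-u-u'}$, which we couple recursively with $\nu_{H-u}$. The same construction works when some vertices are required to be covered, provided both laws are defined.

For part 1, reveal whether each vertex is covered, in decreasing order of $a_u$. By the coupling, the two outcomes at $u$ can be extended to covered sets that differ only at $u$ and at one later vertex. So the martingale increment is at most $2a_u$, and Azuma's inequality applies.

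\emph{The activities.} A vertex on the opposite side from $u$ is entered by the path along an edge of the $\nu_H$-matching. So conditioning on $u$ being uncovered can only make that vertex more likely to be uncovered. For an edge $e=uv$, this gives
$$
q_e=\lambda_e\Pr(u,v\text{ uncovered})\ge\lambda_e\,n^{-3/2}n^{-1/100}.
$$
Hence $q_e\le\lambda_e\le n^{1.51}q_e$.

\emph{The path length.} Consider any activities whose sum at each vertex is at most $\Lambda=2n^{1.51}$. Suppose the coupling has reached $u$ in a subgraph $H'$. Let $p_v$ be the probability that $v$ is uncovered under $\nu_{H'-u}$. The path stops at $u$ or at the next vertex with probability
$$
\frac{1+\sum_v\lambda_{uv}p_v^2}{1+\sum_v\lambda_{uv}p_v}\ge\frac{1}{1+\sqrt\Lambda},
$$
because $p_v\le\sqrt\Lambda\,p_v^2+1/\sqrt\Lambda$. So its expected length is $O(\sqrt\Lambda)$.

For part 2, conditioning on $e\in M$ amounts to deleting its two ends. By two applications of the coupling, this changes $\bE f$ by $O(\sqrt\Lambda\,n^{-0.99})$. Therefore
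$$
\operatorname{Var}f=\sum_ea_e\Pr(e\in M)\bigl(\bE[f\mid e\in M]-\bE f\bigr)=O(n\sqrt\Lambda\,n^{-1.98})=O(n^{-0.225}).
$$
For $|t|\le n^{0.11}$, tilting the law by $e^{tf}$ at most doubles the activities, so this bound also holds for the tilted law. That variance is the second derivative of $\log\bE e^{tf}$. Thus $\bE e^{t(f-\bE f)}=O(1)$ for $t=\pm n^{0.11}$, and Markov's inequality gives part 2.

For part 3, the minimizer of $F$ lies in the box $1/n\le e^{\theta_e}\le n^2$. In this box, the Jerrum--Sinclair chain \cite{JS} samples the monomer-dimer law in polynomial time to any inverse-polynomial accuracy. The gradient of $F$ is the vector of marginals minus $q$. So projected stochastic gradient descent finds, whp in polynomial time, a point with $F(\theta)-\min F\le n^{-30}$. This difference is the relative entropy of the desired law with respect to the law at $\theta$. Pinsker's inequality finishes the proof. \qed

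\section{Proof of Lemma~\ref{lem:nibble}}\label{app:nibble}

Write $x$ for the weights, and add a singleton edge at each vertex to make its load exactly $1$. Let $\theta=\xi^{1/10}$ and $q_t=(1-\theta)^t$. We run for $T=O(\theta^{-1}\log n)$ rounds, stopping when first $q_T\le\theta^{1/10}$.

In round $t$, each edge $e$ inside the surviving vertex set $V_t$ has weight $x_t(e)=x(e)q_t^{1-|e|}$. Pairs of vertices have weight at most $\xi q_T^{-3}\le\xi^{0.9}$. In a fixed order, activate each such edge independently with probability $\theta x_t(e)$. Add an activated edge to the matching if it is not a singleton and meets no earlier activated edge. At the end of the round, delete the vertices of all activated edges.

We show by induction that whp all surviving vertices have $x_t$-load $1\pm\eta_t$, where $\eta_0=0$ and $\eta_{t+1}=(1+5\theta)\eta_t+O(\theta^2)$. Note that $\eta_t=O(\theta q_t^{-5})=O(\sqrt\theta)$.

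Say that an edge $e\ni v$ is \emph{hit away from $v$} if it meets an activated edge not containing $v$. This has probability $\theta(|e|-1)(1\pm\eta_t)\pm O(\theta^2)$. If $v$ survives, its next load equals
$$
D_v=\sum_{e\ni v}x_t(e)(1-\theta)^{1-|e|}\,\one[e\text{ is not hit away from }v],
$$
and $\bE D_v=1\pm((1+5\theta)\eta_t+O(\theta^2))$. Each activation affects $D_v$ by $O(\xi^{0.9})$. These effects, weighted by the activation probabilities, sum to $O(\theta)$. By (C3), whp $|D_v-\bE D_v|\le\theta^2$, which completes the induction. The same argument shows that whp the edges hit away from $v$ have total weight $O(\theta)$.

Now fix $\omega$. A vertex survives a round with probability at most $1-\theta/2$, and one activation changes the surviving $\omega$-weight by at most $4\xi$. By (C3), whp $\omega(V_{t+1})\le(1-\theta/2)\omega(V_t)+\theta^2$. Hence $\omega(V_T)=O(\xi^{1/220})$.

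If a deleted vertex $v$ is not covered by the matching, consider the first activated edge containing it. That edge is either $\{v\}$, or is hit away from $v$ by an earlier activation. Charge $\omega(v)$ to it. Each edge is charged at most $4\xi$. In one round, whp the conditional expectations of the charges sum to at most $\theta\sum_v\omega(v)(\xi+O(\theta))=O(\theta^2)$. By (C1), whp the total charge in the round is $O(\theta^2)$. So the uncovered weight is $O(\xi^{1/220}+\theta\log n)\le\xi^{1/300}$. \qed

\begin{thebibliography}{99}
\small

\bibitem{AP} R.~Adamczak and B.~Polaczyk. Concentration inequalities for some negatively dependent binary random variables. \emph{ALEA}, 20, 2023.

\bibitem{Alon} N.~Alon. Explicit expanders of every degree and size. \emph{Combinatorica}, 41, 2021.

\bibitem{AST} N.~Alon, J.~Spencer, and P.~Tetali. Covering with latin transversals. \emph{Discrete Appl. Math.}, 57:1--10, 1995.

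\bibitem{BGKNT} M.~Bayati, D.~Gamarnik, D.~Katz, C.~Nair, and P.~Tetali. Simple deterministic approximation algorithms for counting matchings. In \emph{STOC}, 2007.

\bibitem{BFPS} R.~Bissacot, R.~Fern\'andez, A.~Procacci, and B.~Scoppola. An improvement of the Lov\'asz local lemma via cluster expansion. \emph{Combin. Probab. Comput.}, 20:709--719, 2011.

\bibitem{CCHMP} D.~Chakraborti, M.~Christoph, Z.~Hunter, R.~Montgomery, and T.~Petrov. Almost-full transversals in equi-$n$-squares. arXiv:2412.07733.

\bibitem{CFS} G.~Chen, F.~Folz, and S.~Shan. Sharp bounds for the Overfull Conjecture in graphs and multigraphs. arXiv:2611.32763.

\bibitem{CG} Z.~Chen and Y.~Gu. Fast sampling of $b$-matchings and $b$-edge covers. In \emph{SODA}, 2024.

\bibitem{CLV} Z.~Chen, K.~Liu, and E.~Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. arXiv:2011.02075.

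\bibitem{DP} M.~Delcourt and L.~Postle. Refined absorption: a new proof of the existence conjecture. arXiv:2402.17855.

\bibitem{EGJ} S.~Ehard, S.~Glock, and F.~Joos. Pseudorandom hypergraph matchings. \emph{Combin. Probab. Comput.}, 29, 2020.

\bibitem{ES} P.~Erd\H os and J.~Spencer. Lopsided Lov\'asz local lemma and latin transversals. \emph{Discrete Appl. Math.}, 30:151--154, 1991.

\bibitem{GKLO} S.~Glock, D.~K\"uhn, A.~Lo, and D.~Osthus. The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$. \emph{Mem. Amer. Math. Soc.}, 284, 2023.

\bibitem{Harris} D.~G. Harris. New bounds for the Moser-Tardos distribution. \emph{Random Structures Algorithms}, 57:97--131, 2020.

\bibitem{HIK} D.~G. Harris, F.~Iliopoulos, and V.~Kolmogorov. A new notion of commutativity for the algorithmic Lov\'asz Local Lemma. arXiv:2008.05569.

\bibitem{HS} D.~G. Harris and A.~Srinivasan. A constructive algorithm for the Lov\'asz Local Lemma on permutations. arXiv:1612.02663.

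\bibitem{HV} N.~Harvey and J.~Vondr\'ak. An algorithmic proof of the Lov\'asz Local Lemma via resampling oracles. arXiv:1504.02044.

\bibitem{JS} M.~Jerrum and A.~Sinclair. Approximating the permanent. \emph{SIAM J. Comput.}, 18, 1989.

\bibitem{Kahn} J.~Kahn. A linear programming perspective on the Frankl--R\"odl--Pippenger theorem. \emph{Random Structures Algorithms}, 8, 1996.

\bibitem{KK} J.~Kahn and P.~M. Kayll. On the stochastic independence properties of hard-core distributions. \emph{Combinatorica}, 17, 1997.

\bibitem{LP} T.~Lesgourgues and L.~Postle. A combinatorial proof of Hilton's conjecture and beyond. arXiv:2609.28966.

\bibitem{Lov} L.~Lov\'asz. A generalization of K\H onig's theorem. \emph{Acta Math. Acad. Sci. Hungar.}, 21, 1970.

\bibitem{McD} C.~McDiarmid. Concentration. In \emph{Probabilistic Methods for Algorithmic Discrete Mathematics}. Springer, 1998.

\bibitem{MPS} R.~Montgomery, A.~Pokrovskiy, and B.~Sudakov. Decompositions into spanning rainbow structures. arXiv:1805.07564.

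\bibitem{OD} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{PP} R.~Pemantle and Y.~Peres. Concentration of Lipschitz functionals of determinantal and other strong Rayleigh measures. \emph{Combin. Probab. Comput.}, 23, 2014.

\bibitem{PS} A.~Pokrovskiy and B.~Sudakov. A counterexample to Stein's equi-$n$-square conjecture. \emph{Proc. Amer. Math. Soc.}, 147:2281--2287, 2019.

\end{thebibliography}

\end{document}
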